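# Fractional Momentum and the Optimal Complexity Exponent for Nonconvex Optimization with Probabilistic Oracles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the computation of second-order stationary points from the probabilistic function, gradient and negative curvature oracles of Berahas, Bollapragada and Dong. Their method needs $\mathcal O(\epsilon^{-2})$ iterations to reach accuracy $(\epsilon,\sqrt\epsilon)$. We show that, if the gradient oracle has relative error $\kappa_g<1$, the optimal number of oracle calls is, up to logarithmic factors,

$$\epsilon^{-\frac32-\frac{\pi}{4(\pi-\arcsin\kappa_g)}}.$$

The exponent increases from $7/4$ towards $2$ and never reaches it. The upper bound holds with high probability, for arbitrarily small success probabilities of the derivative oracles. It also lowers the gradient accuracy attainable under function noise $\epsilon_f$ from order $\epsilon_f^{1/2}$ to order $\epsilon_f^{2/3}$. The method combines momentum of fractional order with a certificate that turns any failure of the momentum iteration into descent. The lower bound holds for all randomized algorithms.

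## 1 Introduction

Let $f:\mathbb R^n\to\mathbb R$ be smooth and possibly nonconvex. We seek an $(\bar\epsilon_g,\bar\epsilon_H)$-stationary point, that is, a point with

$$\|\nabla f(x)\|\le\bar\epsilon_g,\qquad \lambda_{\min}(\nabla^2f(x))\ge-\bar\epsilon_H. \tag{1.1}$$

The only access to $f$ is through oracles that are accurate with some probability. Even an accurate gradient estimate may have an adversarial error of size $\epsilon_g+\kappa_g\|\nabla f(x)\|$.

Berahas, Bollapragada and Dong [1] proved that a negative curvature step-search method reaches (1.1) with high probability in $\mathcal O(\bar\epsilon_g^{-2}+\bar\epsilon_H^{-3})$ iterations, each with $\mathcal O(1)$ oracle calls. Their theorem requires the success probabilities of the gradient and Hessian oracles to satisfy $p_gp_H+p_g+p_H>2$. It also requires $\bar\epsilon_g\gtrsim\epsilon_g+\epsilon_f^{1/2}$. We improve the rate, the probability condition and the noise level. The new rate is governed by

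$$\nu(\kappa):=\frac{\pi}{2(\pi-\arcsin\kappa)}\in[\tfrac12,1),\qquad 0\le\kappa<1.$$

### 1.1 Related Literature

High-probability bounds for step-search and trust-region methods appear in [2, 3]. Scheinberg and Xie [4] allow gradient success probabilities below $1/2$ for first-order stationarity, without acceleration. Their cubic regularization method [5] attains the rate $\epsilon^{-3/2}$ and an $\epsilon_f^{2/3}$ neighborhood. It needs stronger oracles, whose accuracy can be tuned and which supply a Hessian model for Newton-type steps.

With exact gradients and a Lipschitz Hessian, first-order stationarity can be reached at the rate $\epsilon^{-7/4}$ [6, 7]. Zhou [8] proved a matching lower bound by a block-chain construction, and [9, 10] treat randomized methods. We take from [6] the principle that a failure of acceleration should expose nonconvexity, and from [8] the idea of chaining ill-conditioned quadratic blocks.

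Relative errors have mostly been studied for strongly convex problems. With condition number $K$ and fixed $\kappa_g$, the best upper bounds are of order $\sqrt K+\kappa_g^2K$ [11, 12], which gives no acceleration. Vasin and Gasnikov [13] proved a lower bound of order $K^{\nu(\kappa_g)}$ for linear-span methods on quadratics, and left its sharpness open, even for quadratics. The exponent $\nu$, and the use of a gradient oracle that rotates eigenplanes, are due to them. Our analysis also uses the frequency-domain view of algorithms [14, 15] and the standard discretization of fractional integrals [16].

### 1.2 Contributions

First, we prove an upper bound for all $\bar\epsilon_g,\bar\epsilon_H$ above the noise level, all $\kappa_g<1$ and all $p_g,p_H>0$ (Theorem 3.3). For $\bar\epsilon_H\ge\sqrt{L_H\bar\epsilon_g}$, where $L_g$ and $L_H$ are the Lipschitz constants of the gradient and Hessian and $\Delta$ is the initial gap, its leading term is

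$$\widetilde{\mathcal O}\left(\frac1{p_g}\cdot\frac{\Delta\sqrt{L_H}}{\bar\epsilon_g^{3/2}}\Big(\frac{L_g}{\sqrt{L_H\bar\epsilon_g}}\Big)^{\nu(\kappa_g)}\right). \tag{1.2}$$

For example, $\kappa_g=1/2$ gives $\bar\epsilon_g^{-9/5}$. To our knowledge, this is the first rate better than $\bar\epsilon_g^{-2}$ under a constant relative error.

Second, we show that no randomized algorithm improves (1.2) by more than logarithmic factors (Theorem 4.3). Our dependence on $\epsilon_f$ is also optimal when $p_g,p_H\le1/2$ (Proposition 4.4).

Third, we show that the lower bound of [13] is attained on quadratics, up to logarithmic factors (Corollary 3.4).

### 1.3 Paper Organization

Section 2 describes the oracles and the method. Section 3 proves the upper bounds and Section 4 the lower bounds. Section 5 lists what remains open.

### 1.4 Notation

Norms are Euclidean norms or the induced operator norms. For a finite sequence of vectors $\xi=(\xi_i)$ we put $\|\xi\|^2=\sum_i\|\xi_i\|^2$, and scalar matrices act on such sequences through the index $i$. The quadratic model at $x$ is $m_x(s)=\nabla f(x)^{\mathsf T}s+\frac12s^{\mathsf T}\nabla^2f(x)s$. Constants $c,C>0$ may change between occurrences. In Sections 2 and 3 they depend only on $\gamma,\delta_q,\kappa_H,\kappa_\lambda$ from Oracle 3. In Section 4 they are absolute.

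## 2 Assumptions, Oracles, and Algorithm

**Assumption 1.** The gradient of $f$ is $L_g$-Lipschitz, its Hessian is $L_H$-Lipschitz, and $f(x_0)-\inf f\le\Delta$.

The probabilities below are conditional on all earlier calls. An inaccurate reply may be arbitrary.

**Oracle 1.** With probability at least $p_f>\frac12$, the reply $F$ at $x$ satisfies $|F-f(x)|\le\epsilon_f$.

**Oracle 2.** With probability at least $p_g>0$, the reply $g$ at $x$ satisfies $\|g-\nabla f(x)\|\le\epsilon_g+\kappa_g\|\nabla f(x)\|$, where $0\le\kappa_g<1$.

**Oracle 3.** The reply at $x$ is a symmetric matrix $H$. If $\lambda:=\lambda_{\min}(H)<0$, it comes with a direction $q$ such that $q^{\mathsf T}Hq\le\gamma\lambda\|q\|^2$ and $\|q\|=\delta_q|\lambda|$. With probability at least $p_H>0$,

$$|\lambda-\lambda_{\min}(\nabla^2f(x))|\le\epsilon_\lambda+\kappa_\lambda|\lambda_{\min}(\nabla^2f(x))|,\qquad \|(\nabla^2f(x)-H)q\|\le\epsilon_H^2+\kappa_H|\lambda|\|q\|,$$

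the second condition being void if $\lambda\ge0$. Here $0\le\kappa_H<\gamma\le1$, $0\le\kappa_\lambda<1$ and $\delta_q>0$.

**Remark.** Oracles 2 and 3 are those of [1] without the restrictions on $p_g$ and $p_H$. The normalization $\epsilon_H^2$ is the one used in the proofs there, and our $\bar\epsilon_H$ is their $\max\{\bar\epsilon_H,\bar\epsilon_\lambda\}$. Oracle 1 covers both of their noise models. Bounded noise has $p_f=1$. A tail bound $e^{-a(s-\epsilon_f)}$ gives $p_f=3/4$ at level $\epsilon_f+(\log4)/a$.

Fix a slack $0<\eta\le(1-\kappa_g)/5$ and define

$$\theta=\arcsin(\kappa_g+4\eta),\qquad\alpha=2-\frac{2\theta}\pi=\frac1{\nu(\kappa_g+4\eta)},\qquad\Gamma=4\cdot10^7\eta^{-7},\qquad\varepsilon=\frac{\eta\bar\epsilon_g}6,$$

$$c_H=\frac{(\gamma-\kappa_H)(1-\kappa_\lambda)}8,\qquad r_H=\frac{c_H\bar\epsilon_H}{64L_H},\qquad\delta_H=16L_Hr_H^3,$$

$$r=\min\Big\{\sqrt{\frac{\varepsilon}{16\Gamma L_H}},\,r_H\Big\},\qquad\delta_g=\frac{\varepsilon r}\Gamma,\qquad\bar\mu=\frac{\Gamma\varepsilon}r.$$

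Let $\mu_0$ be the smallest of $\bar\mu,2\bar\mu,4\bar\mu,\dots$ that is at least $L_g$, and let $h=\eta/(16\mu_0)$. Then

$$\bar\mu\delta_g=\varepsilon^2,\qquad\delta_g/\bar\mu=r^2/\Gamma^2,\qquad L_Hr^3\le\delta_g/16. \tag{2.1}$$

**Assumption 2.** The noise levels satisfy

$$\epsilon_g\le\frac\varepsilon2,\quad\epsilon_f\le L_Hr^3,\quad\epsilon_\lambda\le\frac{(1-\kappa_\lambda)\bar\epsilon_H}4,\quad\epsilon_H^2\le\frac{\delta_q(\gamma-\kappa_H)(1-\kappa_\lambda)^2\bar\epsilon_H^2}{32}.$$

This assumption holds whenever

$$\bar\epsilon_g\ge12\eta^{-1}\epsilon_g+C\eta^{-8}(L_H\epsilon_f^2)^{1/3},\qquad\bar\epsilon_H\ge C\big(\epsilon_H+\epsilon_\lambda+(L_H^2\epsilon_f)^{1/3}\big). \tag{2.2}$$

The oracles are called in *batches*, with a parameter $\ell\ge1$ fixed in Theorem 3.3.

- A value batch returns the median $\hat F(x)$ of $2\lceil\ell/(2p_f-1)^2\rceil+1$ calls. It is *good* if $|\hat F(x)-f(x)|\le\epsilon_f$.
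- A gradient or Hessian batch consists of $\lceil\ell/p_g\rceil$ or $\lceil\ell/p_H\rceil$ calls. It is *good* if it contains an accurate reply.

Conditionally on the past, each batch is good with probability at least $1-e^{-\ell}$. For value batches this is the Azuma–Hoeffding inequality. The method uses two subroutines.

**Grad$(x)$.** Draw a gradient batch and normalize its members to unit vectors $v_j$, replacing a zero reply by any unit vector. Compute $\sigma_j=(\hat F(x+rv_j)-\hat F(x-rv_j))/(2r)$. Return $\sigma_jv_j$ for an index that maximizes $|\sigma_j|$.

**Probe$(x,w,\rho,\delta)$.** If $w=0$, do nothing. Otherwise put $v=w/\|w\|$, and let $\varphi$ be the parabola interpolating $\hat F(x+tv)-\hat F(x)$ at $t=0,\pm\rho$, with $\varphi(0)=0$. Let $t^*$ minimize $\varphi$ on $[-\rho,\rho]$. If $\varphi(t^*)\le-\delta/2$, *jump* to $x+t^*v$.

**Lemma 2.1.** *Let Assumptions 1 and 2 hold, and let the batches be good.*

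*(i) $\|\mathrm{Grad}(x)-\nabla f(x)\|\le(\kappa_g+\eta)\|\nabla f(x)\|+\varepsilon-L_Hr^2$.*

*(ii) Let $(\rho,\delta)$ be $(r,\delta_g)$ or $(r_H,\delta_H)$. A jump decreases $f$ by at least $\delta/4$. If there is no jump, then for all $s\in\mathbb Rw$,*

$$s^{\mathsf T}\nabla^2f(x)s\ge-2\delta\|s\|^2/\rho^2,\qquad m_x(s)\ge-\delta-\delta\|s\|^2/\rho^2.$$

*Proof.* (i) Let $u=\nabla f(x)$. Each $\sigma_j$ is within $a:=\epsilon_f/r+L_Hr^2/6\le\frac76L_Hr^2$ of $u^{\mathsf T}v_j$. If $i$ is an accurate index and $j$ the selected one, then $|u^{\mathsf T}v_j|\ge|u^{\mathsf T}v_i|-2a$. Hence

$$\operatorname{dist}(u,\mathbb Rv_j)^2\le\operatorname{dist}(u,\mathbb Rv_i)^2+4a\|u\|\le(\epsilon_g+\kappa_g\|u\|)^2+4a\|u\|.$$

Since $2\sqrt{a\|u\|}\le\eta\|u\|+a/\eta$, the error of $\sigma_jv_j$ is at most $(\kappa_g+\eta)\|u\|+\epsilon_g+(1+1/\eta)a$. Finally, $(1+1/\eta)a+L_Hr^2\le3L_Hr^2/\eta\le\varepsilon/2$.

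(ii) In both cases $\epsilon_f+L_H\rho^3\le\delta/8$. The parabola $\varphi(t)-m_x(tv)$ vanishes at $0$ and has modulus at most $2\epsilon_f+L_H\rho^3/6$ at $\pm\rho$. It therefore obeys the same bound on $[-\rho,\rho]$. So on this interval $\varphi(t)$ is within $\delta/4$ of both $m_x(tv)$ and $f(x+tv)-f(x)$, which proves the claim about jumps.

Without a jump, $m_x(tv)=a_1t+a_2t^2\ge-\delta$ on $[-\rho,\rho]$. The endpoints give $a_2\ge|a_1|/\rho-\delta/\rho^2$. This yields the first inequality, and also $m_x(tv)\ge-\delta t^2/\rho^2$ for $|t|\ge\rho$. ∎

We now introduce the momentum weights. Write $(1-\omega)^{-\alpha}=\sum_{j\ge0}c_j\omega^j$. Then $c_0=1$ and, for $j\ge1$,

$$0<c_j=\prod_{i=1}^j\Big(1+\frac{\alpha-1}i\Big)\le3j^{\alpha-1}. \tag{2.3}$$

The limiting cases $\alpha=1$ and $\alpha=2$ correspond to gradient descent and to undamped momentum. Let $D$ be the $k\times k$ lower triangular Toeplitz matrix with symbol $(1-\omega)^\alpha$, so that $(D^{-1})_{ij}=c_{i-j}$ for $i\ge j$.

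The next lemma is the core of the analysis. Part (i) is a gain bound for positive definite matrices. Part (ii) shows that positivity is needed along only $k$ computable directions. We use the following classical fact [17]: a real symmetric matrix polynomial $P(t)$ that is positive semidefinite for all $t\in\mathbb R$ equals $R(t)^{\mathsf T}R(t)$ for a real rectangular matrix polynomial $R$, whose degree is then at most half that of $P$.

**Lemma 2.2.** *Let $\mu>0$, $\tau=(h\mu)^{-1/\alpha}$ and $k\ge1$. Given a symmetric matrix $B$ and vectors $\bar\xi,s_0,\dots,s_{k-1}\in\mathbb R^n$, put $\xi_i=\bar\xi+Bs_i$ and $e=-Ds/h-\xi$.*

*(i) If $B\succeq\mu I$, then $\sin\theta\,\|\xi\|\le\|e\|+\sqrt\tau\|\bar\xi\|$.*

*(ii) There is a matrix $\Omega\in\mathbb R^{k\times k}$, depending only on $k,h,\mu,\theta,\eta$, such that for every symmetric $B$ the vectors $w=\Omega s$ satisfy*

$$\|e\|^2+\frac\tau\eta\|\bar\xi\|^2-(\sin\theta-\eta)^2\|\xi\|^2\ge\sum_{l}w_l^{\mathsf T}(B-\mu I)w_l.$$

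*Proof.* Diagonalize $B$. By Minkowski's inequality for (i), and by summation for (ii), it suffices to treat $n=1$.

(i) For $|\omega|\le1$, the number $(1-\omega)^\alpha$ lies in the sector $|\arg|\le\pi\alpha/2=\pi-\theta$. Therefore

$$|(1-\omega)^\alpha+t|\ge\sin\theta\,\max\{t,|1-\omega|^\alpha\}\qquad(t\ge0). \tag{2.4}$$

With $\mathbf 1=(1,\dots,1)$, the definitions give $(D+hB)\xi=\bar\xi D\mathbf 1-hBe$. The norm of a lower triangular Toeplitz matrix is at most the supremum of its symbol on the unit disk. So (2.4) gives $\|hB(D+hB)^{-1}\|\le1/\sin\theta$.

The entries of $(D+hB)^{-1}D\mathbf 1$ are the first $k$ Taylor coefficients of $(1-\omega)^{\alpha-1}/((1-\omega)^\alpha+hB)$. Since $hB\ge\tau^{-\alpha}$, this function has modulus at most $1/(\sin\theta\max\{1/\tau,|1-\omega|\})$. By Parseval's identity and $|1-e^{\mathrm it}|\ge2|t|/\pi$,

$$\sin^2\theta\,\|(D+hB)^{-1}D\mathbf 1\|^2\le\frac1{2\pi}\int_{-\pi}^\pi\max\{1/\tau,2|t|/\pi\}^{-2}\,dt\le\tau.$$

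The two estimates prove (i).

(ii) Write $B=\mu+\lambda$. The left-hand side of (ii) is a quadratic form in $(s,\bar\xi)\in\mathbb R^{k+1}$. Its matrix $P(\lambda)$ is a polynomial of degree at most two in $\lambda$. Squaring (i) and using

$$(X+Y)^2\le\frac{\sin\theta}{\sin\theta-\eta}X^2+\frac{\sin\theta}\eta Y^2$$

shows that $P(\lambda)\succeq0$ for $\lambda\ge0$. Thus $P(t^2)=R(t)^{\mathsf T}R(t)$ with $R(t)=R_0+tR_1+t^2R_2$. Averaging over $\pm t$ gives the polynomial identity

$$P(\lambda)=(R_0+\lambda R_2)^{\mathsf T}(R_0+\lambda R_2)+\lambda R_1^{\mathsf T}R_1,$$

which holds for negative $\lambda$ as well.

The diagonal entry of $P(\lambda)$ belonging to $\bar\xi$ does not depend on $\lambda$. Comparing coefficients of $\lambda^2$, and then of $\lambda$, shows that the corresponding columns of $R_2$ and $R_1$ vanish. Let $\Omega$ be the square root of the remaining $k\times k$ block of $R_1^{\mathsf T}R_1$. The form is then at least $\lambda\|\Omega s\|^2$ for every real $\lambda$. ∎

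**Algorithm 1.** Start from $x=x_0$. An iteration runs the two routines below at $x$. Curvature goes first if $\delta_H\le\delta_g$, and Descent goes first otherwise. A jump replaces $x$ and starts a new iteration at once. If both routines finish without a jump, return $x+\bar y$.

*Curvature.* Draw a Hessian batch at $x$. Call Probe$(x,q,r_H,\delta_H)$ for every direction $q$ that it supplies.

*Descent.* Here "probe $w$" means Probe$(x,w,r,\delta_g)$. Probe $\mathrm{Grad}(x)$ and set $\bar y=0$. Then, for $\mu=\mu_0,\mu_0/2,\dots,\bar\mu$, perform the following *stage*, with $T=\lceil900\eta^{-3}(h\mu)^{-1/\alpha}\rceil$.

1. For $i=0,\dots,T-1$, compute
$$z_i=\bar y-h\sum_{j<i}c_{i-j}d_j,\qquad d_i=\mathrm{Grad}(x+z_i)+2\mu z_i,\qquad y_i=z_i-hd_i.$$
Leave this loop, before calling Grad, if $\|z_i\|>r$. Let $k$ be the number of completed steps.
2. If $k\ge1$, put $s_i=y_i-\bar y$ and $w=\Omega s$, with $\Omega$ from Lemma 2.2. Probe all $y_i$ and all $w_l$. Then replace $\bar y$ by $\frac1k\sum_{i<k}y_i$.

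**Remark.**

- The matrix $\Omega$ does not depend on $f$ or $n$. It can be precomputed by semidefinite programming, without oracle calls.
- All stages are regularized towards the same point $x$. This lets the method follow decreasing values of $\mu$ without leaving the ball where $m_x$ is accurate.
- Function values are never used to check the small decrease of one gradient step. This is why larger function noise is tolerated.

## 3 Convergence Analysis

### 3.1 One iteration

Throughout this subsection, Assumptions 1 and 2 hold and all batches are good. Write $b=\nabla f(x)$, $A=\nabla^2f(x)$ and $m=m_x$.

**Lemma 3.1.** *If Curvature finishes without a jump, then $\lambda_{\min}(A)>-\bar\epsilon_H/2$.*

*Proof.* Suppose otherwise. An accurate reply then has $\lambda\le-(1-\kappa_\lambda)\bar\epsilon_H/4$. By Assumption 2, $v=q/\|q\|$ satisfies

$$v^{\mathsf T}Av\le-(\gamma-\kappa_H)|\lambda|+\frac{\epsilon_H^2}{\delta_q|\lambda|}\le-\frac{\gamma-\kappa_H}2|\lambda|\le-c_H\bar\epsilon_H.$$

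But Lemma 2.1(ii) gives $v^{\mathsf T}Av\ge-2\delta_H/r_H^2=-c_H\bar\epsilon_H/2$, a contradiction. ∎

**Lemma 3.2.** *If Descent finishes without a jump, then $\|\bar y\|\le r$ and $\|\nabla f(x+\bar y)\|\le\bar\epsilon_g$.*

*Proof.* For the stage with parameter $\mu$, put $\beta=\sqrt{\mu\delta_g}\ge\varepsilon$. We show by induction that

$$\max\{\|\nabla m(\bar y)\|,\ \mu\|\bar y\|\}\le10\beta/\eta \tag{3.1}$$

at the start of the stage, and that the same bound holds with $5$ in place of $10$ at its end. The latter bound implies (3.1) for $\mu/2$.

By (2.1), $\delta_g/r^2\le\mu/4$. So Lemma 2.1(ii) shows that every vector $s$ on a probed line satisfies

$$s^{\mathsf T}As\ge-\tfrac\mu2\|s\|^2,\qquad m(s)\ge-\delta_g-\tfrac\mu4\|s\|^2. \tag{3.2}$$

*Start of the first stage.* Here $\bar y=0$, and (3.1) is clear if $\|b\|\le2\varepsilon/\eta$. Otherwise Lemma 2.1(i) gives $\|\mathrm{Grad}(x)-b\|\le(1-\eta)\|b\|$. The unit vector $v$ along $\mathrm{Grad}(x)$ then satisfies $(b^{\mathsf T}v)^2\ge\eta\|b\|^2$. By (3.2) and $L_g\le\mu_0$, we have $t\,b^{\mathsf T}v+\mu_0t^2\ge-\delta_g$ for all $t$. Hence $(b^{\mathsf T}v)^2\le4\beta^2$, and (3.1) follows.

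*Errors within a stage.* Assume (3.1). Then $\|z_0\|=\|\bar y\|\le r$ by (2.1), so $k\ge1$. For $i<k$ define

$$u_i=\nabla m(y_i),\qquad\xi_i=u_i+2\mu y_i,\qquad e_i=d_i-\xi_i.$$

Applying (3.2) to $s=2y_i$ gives $u_i^{\mathsf T}y_i\ge-\frac12\delta_g-\frac\mu2\|y_i\|^2$. Expanding $\|\xi_i\|^2$, we obtain

$$\|u_i\|^2+2\mu^2\|y_i\|^2\le\|\xi_i\|^2+2\beta^2. \tag{3.3}$$

Since $\|z_i\|\le r$, we have $\|\nabla f(x+z_i)-u_i\|\le L_Hr^2/2+L_gh\|d_i\|$. Also $e_i=\mathrm{Grad}(x+z_i)-u_i+2\mu hd_i$. Lemma 2.1(i) and (3.3) therefore give

$$\|e_i\|\le(\kappa_g+\eta)\|u_i\|+\varepsilon+2(L_g+\mu)h\|d_i\|\le(\kappa_g+\eta)\|\xi_i\|+\tfrac52\beta+\tfrac\eta4\|d_i\|.$$

Combining this with $\|d_i\|\le\|\xi_i\|+\|e_i\|$ and $\eta\le1/5$ yields

$$\|d_i\|\le3\|\xi_i\|+3\beta,\qquad\|e_i\|\le(\kappa_g+2\eta)\|\xi_i\|+3\beta. \tag{3.4}$$

*The certificate.* The recursion says that $s=-hD^{-1}d$, so $e=-Ds/h-\xi$. Hence Lemma 2.2(ii) applies with $B=A+2\mu I$ and $\bar\xi=\nabla m(\bar y)+2\mu\bar y$. Its right-hand side is nonnegative by (3.2), because every $w_l$ was probed.

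By (3.1), $\|\bar\xi\|\le30\beta/\eta$, so $\tau\|\bar\xi\|^2/\eta\le T\beta^2$. Using (3.4),

$$(\kappa_g+3\eta)\|\xi\|\le\|e\|+\sqrt T\beta\le(\kappa_g+2\eta)\|\xi\|+4\sqrt T\beta.$$

It follows that

$$\|\xi\|\le4\sqrt T\beta/\eta,\qquad\|d\|\le13\sqrt T\beta/\eta. \tag{3.5}$$

*The loop is completed.* Suppose that $k<T$. We have $T\le901\eta^{-3}\tau$, and so $hT^\alpha\le901^2\eta^{-6}/\mu$. By (2.3), (3.5) and the Cauchy–Schwarz inequality,

$$\|z_k\|\le\|\bar y\|+3hT^{\alpha-1/2}\|d\|\le\Big(\frac{10}\eta+\frac{39\cdot901^2}{\eta^7}\Big)\frac\beta\mu\le\Gamma\sqrt{\delta_g/\mu}\le r.$$

This contradicts the exit test, so $k=T$.

*End of the stage.* The map $\nabla m$ is affine. By convexity, (3.3) and (3.5), the new $\bar y$ satisfies

$$\|\nabla m(\bar y)\|^2+2\mu^2\|\bar y\|^2\le\|\xi\|^2/T+2\beta^2\le25\beta^2/\eta^2.$$

This completes the induction.

In the last stage $\beta=\varepsilon$. Thus $\|\bar y\|\le5r/(\eta\Gamma)\le r$, and $\|\nabla f(x+\bar y)\|\le5\varepsilon/\eta+L_Hr^2/2\le\bar\epsilon_g$. ∎

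### 3.2 High-probability complexity

Define $R=\min\{\sqrt{\bar\epsilon_g/L_H},\ \bar\epsilon_H/L_H\}$ and

$$N_g=\eta^{-16}\Big(1+\frac\Delta{\bar\epsilon_gR}\Big)\Big(1+\frac{L_gR}{\bar\epsilon_g}\Big)^{\nu(\kappa_g+4\eta)},\qquad N_H=1+\frac{L_H^2\Delta}{\bar\epsilon_H^3},\qquad N=\frac{N_g}{p_g}+\frac{N_H}{p_H}.$$

**Theorem 3.3.** *Let Assumptions 1 and 2 hold, let $\zeta\in(0,1)$, and take $\ell=C_0\log(2N/\zeta)$ for a sufficiently large constant $C_0$. With probability at least $1-\zeta$, Algorithm 1 returns a point satisfying (1.1) after at most*

$$C\ell N_g/p_g,\qquad C\ell N_H/p_H,\qquad C\ell^2N/(2p_f-1)^2$$

*calls to the gradient, Hessian and function oracles, respectively.*

*Proof.* Suppose first that all batches are good. By Lemma 2.1(ii), Descent jumps at most $4\Delta/\delta_g$ times and Curvature at most $4\Delta/\delta_H$ times, so the algorithm terminates. The returned point has gradient norm at most $\bar\epsilon_g$ by Lemma 3.2. By Lemma 3.1, its smallest Hessian eigenvalue is at least $-\bar\epsilon_H/2-L_Hr\ge-\bar\epsilon_H$.

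The routine that goes second runs only when it jumps or the algorithm ends. The routine that goes first has the smaller threshold. Hence Descent runs at most $1+8\Delta/\delta_g$ times, and Curvature at most $1+8\Delta/\delta_H\le CN_H$ times.

We have $c\eta^4R\le r\le R$. This gives $\delta_g\ge c\eta^{12}\bar\epsilon_gR$ and $\mu_0/\bar\mu\le2(1+L_gR/\bar\epsilon_g)$. The stage lengths grow geometrically, so one run of Descent calls Grad at most

$$C\eta^{-3}(h\bar\mu)^{-1/\alpha}\le C\eta^{-4}(1+L_gR/\bar\epsilon_g)^{1/\alpha}$$

times. It makes at most twice as many probes. In total there are at most $CN_g$ gradient batches, $CN_H$ Hessian batches and $C\ell N$ value batches, which gives the stated counts.

This argument shows that the algorithm terminates as claimed provided that its first $C\ell N$ batches are good, where $C$ does not depend on $C_0$. That event fails with probability at most $C\ell Ne^{-\ell}\le\zeta$. ∎

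**Remark.**

- Put $K=L_gR/\bar\epsilon_g$ and $\eta=(1-\kappa_g)/(5\log(e+K))$. Then $(1+K)^{\nu(\kappa_g+4\eta)}=\mathcal O((1+K)^{\nu(\kappa_g)})$, which gives (1.2). The first condition in (2.2) then carries logarithmic factors. A fixed $\eta$ avoids them and still gives an exponent below $2$.
- Let $\bar\epsilon_H=\bar\epsilon_g^t$ with $\frac12\le t\le1$, and let the other parameters be fixed. Our exponent is $\max\{1+t+(1-t)\nu(\kappa_g),\,3t\}$, against $\max\{2,3t\}$ in [1]. For $t<\frac12$ it is the same as at $t=\frac12$, and for $t>1$ it is $3t$. So it is never larger than in [1], and it is strictly smaller for all $t<\frac23$.
- Unlike the method of [1], Algorithm 1 takes $L_g$, $L_H$ and $\Delta$ as inputs. The guarantee in [1] concerns the first time at which a stationary point is visited, and for that criterion these inputs can be dropped. Run interleaved copies with guesses $(2^i,2^j,2^l)$, giving each a share of the calls proportional to $[(1+|i|)(1+|j|)(1+|l|)]^{-2}$. One copy overestimates each quantity by a factor at most two. This costs logarithmic factors, and a constant factor in (2.2).

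### 3.3 Strongly convex quadratics

**Corollary 3.4.** *Let $f$ be quadratic with $0\prec\mu I\preceq\nabla^2f\preceq L_gI$, and let Oracle 2 have $p_g=1$ and $\epsilon_g=0$. Then $C\eta^{-3}(L_g/\mu)^{\nu(\kappa_g+4\eta)}$ gradient calls, and no other calls, reduce $\|\nabla f\|$ by a factor of three.*

*Proof.* Start from $\bar y$. Take $h=\eta/(16L_g)$, $\tau=(h\mu)^{-1/\alpha}$ and $T=\lceil\tau/\eta^2\rceil$. Run the recursion of step 1 without the exit test, with $d_i$ the oracle's reply at $z_i$. Put $\xi_i=\nabla f(y_i)$ and $e_i=d_i-\xi_i$.

Then $\|e_i\|\le\kappa_g\|\xi_i\|+2L_gh\|d_i\|$. Hence $\|d_i\|\le3\|\xi_i\|$ and $\|e_i\|\le(\kappa_g+\eta)\|\xi_i\|$. Lemma 2.2(i) gives $3\eta\|\xi\|\le\sqrt\tau\|\nabla f(\bar y)\|$. The gradient at the average of the $y_i$ has norm at most $\|\xi\|/\sqrt T\le\|\nabla f(\bar y)\|/3$. ∎

With $\eta$ of order $1/\log(eL_g/\mu)$, this matches the lower bound of [13] up to logarithmic factors.

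## 4 Lower Bounds

We build one hard quadratic block, chain copies of it, and embed the chain in a random subspace. The first two steps adapt ideas from [13] and [8]. The gates and the random embedding follow the pattern of [18], and the oracle that answers only with probability $p_g$ follows [19].

**Lemma 4.1.** *Let $0\le\theta<\pi/2$, $\alpha=2-2\theta/\pi$, $T\ge2$ an integer, and $\mu=T^{-\alpha}$. There are a finite-dimensional Euclidean space $\mathcal E$, a symmetric operator $A$ with $\mu I\preceq A\preceq4I$, an operator $\Phi$ with $\|\Phi-I\|\le\sin\theta$, and unit vectors $u,v$ such that*

$$v\perp\mathcal K_T,\qquad\mu\langle v,A^{-1}u\rangle\ge c_0:=1/25,$$

*where $\mathcal K_j=\operatorname{span}\{(\Phi A)^i\Phi u:0\le i<j\}$.*

*Proof.* Work first in complex $L^2$ of the unit circle with the uniform probability measure, regarded as a real Hilbert space. Put $\varrho=1-1/T$ and

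$$\Psi(\omega)=(1-\varrho\omega)(1-\varrho\bar\omega)^{\alpha-1}.$$

Then $|\Psi|=|1-\varrho\omega|^\alpha\in[\mu,4]$ and $|\arg\Psi|\le(2-\alpha)\pi/2=\theta$. Let $A$ and $\Phi$ be multiplication by $|\Psi|$ and by $\cos\theta\,\Psi/|\Psi|$. For $|t|\le\theta$ we have $|e^{\mathrm it}\cos\theta-1|\le\sin\theta$, so $\|\Phi-I\|\le\sin\theta$.

Let $y=(1-\varrho\omega)^{-1}(1-\varrho\bar\omega)^{-2}$ and $u=Ay/\|Ay\|$. Then $\Phi u$ is a multiple of $(1-\varrho\bar\omega)^{\alpha-3}$, whose highest Fourier frequency is $0$. Each application of $\Phi A$ raises the highest frequency by exactly one. So the vectors spanning $\mathcal K_T$ are linearly independent and have frequencies below $T$.

The coefficient of $y$ at frequency $j\ge0$ is $\varrho^j(1-\varrho^2)^{-2}$. Using $\varrho^T\ge1/4$ and $1/T\le1-\varrho^2\le2/T$, we get

$$\operatorname{dist}(y,\mathcal K_T)^2\ge\frac{\varrho^{2T}}{(1-\varrho^2)^5}\ge\frac{T^5}{512},\qquad\|Ay\|^2\le T^{4-2\alpha}\int|1-\varrho\omega|^{-2}\le T^{5-2\alpha}.$$

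Hence $\mu\operatorname{dist}(A^{-1}u,\mathcal K_T)\ge512^{-1/2}>c_0$.

Now replace the uniform measure by the uniform measure on the roots of unity of a large order. The Gram matrix of the finitely many continuous functions involved converges as the order grows, so the strict inequality persists. Let $v$ be the normalized component of $A^{-1}u$ orthogonal to $\mathcal K_T$. ∎

Put $t_*=c_0^2/4$. Fix smooth nondecreasing functions $\psi$ and $\phi$ on $\mathbb R$, both constant near $\pm\infty$, such that:

- $\psi=0$ on $(-\infty,t_*/2]$ and $\psi=1$ on $[t_*,\infty)$;
- $0\le\phi\le5$, and $\phi'=1$ on $[-2,2]$.

For $z=(z_1,\dots,z_M)\in\mathcal E^M$ write $s_j=\langle u,z_j\rangle$ and $t_j=\langle v,z_j\rangle$, and set $t_0=t_*$. Define

$$F(z)=\frac12\sum_{j=1}^M\langle z_j,Az_j\rangle-\mu S(z),\qquad S(z)=\sum_{j=1}^M\psi(t_{j-1})\phi(s_j).$$

Then $0\le S\le5M$ and $\|\nabla S\|\le C\sqrt M$. Terms of $S$ whose indices have equal parity involve disjoint blocks, so $\|\nabla^2S\|$ and $\|\nabla^3S\|$ are at most $C$. We let $\Phi$ act blockwise on $\mathcal E^M$.

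**Lemma 4.2.** *Let $J=M(T+1)$.*

*(i) If $t_M<t_*$, then $\|\nabla F(z)\|>t_*\mu$.*

*(ii) There are subspaces $\{0\}=V_0\subseteq\dots\subseteq V_J=\mathcal E^M$ such that $t_M=0$ on $V_{J-1}$, and $\Phi\nabla F(V_i)\subseteq V_{i+1}$ for all $i<J$.*

*Proof.* (i) Let $j$ be the first index with $t_j<t_*$. The $j$th block of $\nabla F$ is $Az_j-\mu(a_1u+a_2v)$. Here $a_1=\phi'(s_j)\ge0$, and $a_2=\psi'(t_j)\phi(s_{j+1})\ge0$, with $a_2=0$ if $j=M$.

Suppose that this block equals $\mu\xi$ with $\|\xi\|\le t_*$. Then $z_j=Q(a_1u+a_2v+\xi)$, where $Q=\mu A^{-1}$ satisfies $0\prec Q\preceq I$. We have $\langle v,Qu\rangle\ge c_0$, and hence $\langle v,Qv\rangle\ge c_0^2$ by the Cauchy–Schwarz inequality. Therefore

$$t_*>t_j\ge c_0a_1+c_0^2a_2-t_*,$$

which forces $a_1,a_2<1/2$. But then $|s_j|\le\|z_j\|\le2$, so $a_1=1$, a contradiction.

(ii) For $1\le j\le M$ and $1\le i\le T$, set

$$V_{(j-1)(T+1)+i}=\mathcal E^{j-1}\times\mathcal K_i\times\{0\},\qquad V_{j(T+1)}=\mathcal E^j\times\{0\}.$$

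Suppose that $z_j\in\mathcal K_i$ for some $0\le i\le T$, where $\mathcal K_0=\{0\}$, and that all later blocks of $z$ vanish. Then $t_j=0$, and $\psi(0)=\psi'(0)=0$. So the later blocks of $\nabla F$ vanish, and its $j$th block lies in $Az_j+\mathbb Ru$. The operator $\Phi$ maps this set into $\mathcal K_{i+1}$. ∎

**Theorem 4.3.** *Let $\kappa_g\in[0,1)$ and $p_g\in(0,1]$, and let $\epsilon_f,\epsilon_g,\epsilon_\lambda>0$ be arbitrary. Put $\varsigma=\min\{\epsilon_\lambda,\sqrt{L_H\bar\epsilon_g}\}$, and assume that $\varsigma<L_g$ and $\Delta\ge C\bar\epsilon_g^2/\varsigma$. There is a dimension $n$ with the following property. For every randomized algorithm there are a function satisfying Assumption 1 and Oracles 1–3, with $p_f=p_H=1$, such that with probability at least $2/3$ each of the first*

$$\left\lfloor\frac c{p_g}\cdot\frac{\Delta\varsigma}{\bar\epsilon_g^2}\Big(\frac{L_g}\varsigma\Big)^{\nu(\kappa_g)}\right\rfloor$$

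*query points has gradient norm greater than $\bar\epsilon_g$. A returned point counts as a query.*

*Proof.* Assume that $x_0=0$. If $\kappa_g=0$, take $\theta=0$. Otherwise take $\theta<\arcsin\kappa_g$ so close to it that $(L_g/\varsigma)^{1/\alpha}\ge\frac12(L_g/\varsigma)^{\nu(\kappa_g)}$. Let $T=\lceil(L_g/\varsigma)^{1/\alpha}\rceil$, so that $\varsigma/(4L_g)\le\mu\le\varsigma/L_g$. The number $M$ of blocks is fixed below.

*The function.* Let $U:\mathcal E^M\to\mathbb R^n$ be a linear isometry, where $n>n_0:=\dim\mathcal E^M$. Write $z=U^{\mathsf T}x$ and $G(z)=F(z)-\frac\mu2\|z\|^2$. Define

$$f(x)=\tfrac\mu2\|x\|^2+\chi(x)G(z),\qquad\chi(x)=\chi_0\big(\Lambda^{-1}\log(\|x\|/R_1)\big).$$

Here $\chi_0$ is a fixed smooth function decreasing from $1$ on $(-\infty,0]$ to $0$ on $[1,\infty)$. We take $R_1$ to be a large constant times $\sqrt M$, and $\Lambda$ to be a large multiple of $1/\mu$. The cutoff vanishes for $\|x\|\ge R_2:=R_1e^\Lambda$.

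For $\|x\|\ge R_1$ we have $\|\nabla^iG(z)\|\le C\|x\|^{2-i}$ for $i=0,1,2$, and $\|\nabla^i\chi\|\le C/(\Lambda\|x\|^i)$ for $i=1,2,3$. So for $i\le3$, the terms of $\nabla^if$ that contain a derivative of $\chi$ have norm at most $C\|x\|^{2-i}/\Lambda$. For an absolute constant $C_1\ge1$, it follows that

$$\|\nabla^2f\|\le C_1,\qquad\|\nabla^3f\|\le C_1\mu,\qquad|\lambda_{\min}(\nabla^2f)|\le C_1\mu,\qquad f(0)-\inf f\le5\mu M. \tag{4.1}$$

The upper bound on $\lambda_{\min}$ uses a direction orthogonal to the range of $U$.

Let $f_0(x)=\frac\mu2\|x\|^2+G(z)$. Then $\nabla f_0=U\nabla F(z)+\mu(x-Uz)$, so $\|\nabla f_0\|\ge\|\nabla F(z)\|$. For $\|x\|\le R_1$ we have $f=f_0$. For $\|x\|\ge R_1$ we have $\langle\nabla G(z),z\rangle\ge-C\mu\sqrt M\|x\|\ge-\mu\|x\|^2/4$. This gives $\langle\nabla f_0,x\rangle\ge0$ and $\|\nabla f\|\ge\mu\|x\|/2$. Together with Lemma 4.2(i),

$$\|\nabla f(x)\|>t_*\mu\quad\text{whenever }\|x\|\ge R_1\text{ or }t_M(z)<t_*. \tag{4.2}$$

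*Scaling.* The actual instance is $a\rho^2f(x/\rho)$, where

$$a=\frac{L_g}{C_1},\qquad\rho=\frac{\bar\epsilon_g}{t_*a\mu},\qquad M=\Big\lfloor\frac{t_*^2\varsigma\Delta}{20C_1\bar\epsilon_g^2}\Big\rfloor.$$

By (4.1), it satisfies Assumption 1, and its smallest Hessian eigenvalue has modulus at most $\varsigma\le\epsilon_\lambda$. So $H=0$ is always an accurate reply of Oracle 3. The threshold in (4.2) becomes $\bar\epsilon_g$. We continue in the unscaled units, where the absolute tolerances remain positive.

*The other oracles.* For $z'\in\mathcal E^M$ define

$$\hat g(x,z')=\mu x+\chi(x)U\big(\Phi\nabla F(z')-\mu z'\big)+G(z')\nabla\chi(x).$$

Then $\|\hat g(x,z)-\nabla f(x)\|\le\sin\theta\,\chi\|\nabla f_0\|$. We claim that this is at most $\kappa_g\|\nabla f\|$ for large $\Lambda$. The claim is clear for $\|x\|\le R_1$. For $\|x\|>R_1$, use $\nabla f=\chi\nabla f_0+(1-\chi)\mu x+G\nabla\chi$ and $\langle\nabla f_0,x\rangle\ge0$ to get

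$$\chi\|\nabla f_0\|\le\|\nabla f-G\nabla\chi\|\le\Big(1+\frac C{\mu\Lambda}\Big)\|\nabla f\|.$$

The claim now follows from the choice of $\theta$.

Let $P_i$ be the orthogonal projector onto $V_i$, and let $0<\sigma<t_*$. Define $[z]=P_iz$, where $i$ is the largest index with $\|(P_i-P_{i-1})z\|>\sigma$, and $i=0$ if there is none. Then $\|z-[z]\|\le\sigma\sqrt J$. Moreover,

$$\|z-P_kz\|\le\sigma\quad\Longrightarrow\quad[z]=[P_kz]\in V_k. \tag{4.3}$$

Oracle 1 returns $\frac\mu2\|x\|^2+\chi(x)G([z])$. Oracle 2 tosses an independent coin and returns $\hat g(x,[z])$ with probability $p_g$, and zero otherwise. The truncation matters only for $\|x\|\le R_2$. By uniform continuity, both oracles are therefore admissible for a sufficiently small $\sigma$ that does not depend on $n$ or $U$.

*Information.* We may let each query return the replies of all three oracles. Draw $U$ uniformly at random. Condition on the algorithm's seed and on the coins, and let $k_t$ be the number of successful coins before query $t$, capped at $J$.

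Consider an auxiliary run in which query $t$ is answered with $P_{k_t}z$ in place of $z$. By induction and Lemma 4.2(ii), its query $x_t$ depends on $U$ only through the restriction of $U$ to $V_{k_t}$. Given that restriction, the rest of $U$ is uniformly distributed in the orthogonal complement. Hence

$$\mathbb P\big[\|x_t\|\le R_2,\ \|(I-P_{k_t})U^{\mathsf T}x_t\|>\sigma\big]\le\frac{n_0R_2^2}{(n-n_0)\sigma^2}.$$

Let $m=\lfloor J/(4p_g)\rfloor$. For large $n$, with probability at least $11/12$ none of these events occurs for $t\le m$. In that case the true and auxiliary runs coincide, by (4.3) and because replies do not depend on $U$ when $\|x\|>R_2$.

By Markov's inequality, $k_m<J$ with probability at least $3/4$. When both events hold, each of the first $m$ queries has $\|x_t\|>R_2$ or $t_M(U^{\mathsf T}x_t)\le\sigma<t_*$, so (4.2) applies. This happens with probability at least $2/3$ for random $U$, and hence for some fixed $U$. Finally, $J\ge MT\ge c\Delta\varsigma\bar\epsilon_g^{-2}(L_g/\varsigma)^{\nu(\kappa_g)}$. ∎

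**Remark.** For $\bar\epsilon_H\ge\sqrt{L_H\bar\epsilon_g}$, Assumption 2 allows $\epsilon_\lambda=(1-\kappa_\lambda)\sqrt{L_H\bar\epsilon_g}/4$. With this choice, Theorem 4.3 matches (1.2) in $\bar\epsilon_g,\Delta,L_g,L_H$ and $p_g$, up to logarithmic factors.

The last result concerns the powers of $\epsilon_f$ in (2.2).

**Proposition 4.4.** *Let $p_g,p_H\le1/2$, $0<\epsilon_f\le L_g^3/L_H^2$ and $\Delta\ge2\epsilon_f$. Suppose that*

$$\bar\epsilon_g<(L_H\epsilon_f^2)^{1/3}/\sqrt2\qquad\text{or}\qquad\bar\epsilon_H<(L_H^2\epsilon_f)^{1/3}/8.$$

*Then no algorithm returns a point satisfying (1.1) with probability greater than $1/2$ on all instances, however many calls it makes.*

*Proof.* Let $n=1$, $\rho=(\epsilon_f/L_H)^{1/3}$ and $t=x/\rho$. In the first case use the pair $\epsilon_f\cos t$ and $\epsilon_f\sin t$. At every point, one of their derivatives has modulus at least $\epsilon_f/(\sqrt2\rho)$. In the second case use the pair $\frac{\epsilon_f}2(\pm\cos t-\frac1{16}\cos2t)$. At every point, one of their second derivatives is at most $-\epsilon_f/(8\rho^2)$. In either case no point satisfies (1.1) for both members of the pair.

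All four functions satisfy Assumption 1 and are bounded by $\epsilon_f$ in modulus. Let Oracle 1 return zero. Let Oracles 2 and 3 return the exact derivatives of a member of the pair chosen uniformly at each call. These oracles are admissible for both members, and their replies have the same law for both. So the two success probabilities sum to at most one. ∎

## 5 Final Remarks

Under the oracles of [1], the optimal exponent for reaching accuracy $(\epsilon,\sqrt\epsilon)$ is $\frac32+\frac12\nu(\kappa_g)$. Every relative error below one therefore permits some acceleration, and every positive relative error limits it.

Several questions remain. Our upper and lower bounds differ by logarithmic factors. For $\bar\epsilon_H\ll\sqrt{L_H\bar\epsilon_g}$, Theorem 3.3 applies, but we have not proved it optimal. Corollary 3.4 does not cover strongly convex functions that are not quadratic. Finally, the constants in Algorithm 1 are large and each stage stores all of its iterates, so we make no claim about practical performance.

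## References

[1] A. S. Berahas, R. Bollapragada, and W. Dong. Negative curvature methods with high-probability complexity guarantees for stochastic nonconvex optimization. arXiv:2603.03625, 2026.

[2] B. Jin, K. Scheinberg, and M. Xie. High probability complexity bounds for adaptive step search based on stochastic oracles. arXiv:2106.06454.

[3] L. Cao, A. S. Berahas, and K. Scheinberg. First- and second-order high probability complexity bounds for trust-region methods with noisy oracles. *Mathematical Programming*, 2023.

[4] K. Scheinberg and M. Xie. Stochastic adaptive optimization with unreliable inputs: a unified framework for high-probability complexity analysis. arXiv:2511.19411, 2025.

[5] K. Scheinberg and M. Xie. First- and second-order stochastic adaptive regularization with cubics: high probability iteration and sample complexity. arXiv:2308.13161.

[6] Y. Carmon, J. C. Duchi, O. Hinder, and A. Sidford. "Convex until proven guilty": dimension-free acceleration of gradient descent on non-convex functions. *ICML*, 2017.

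[7] H. Li and Z. Lin. Restarted nonconvex accelerated gradient descent: no more polylogarithmic factor in the $O(\epsilon^{-7/4})$ complexity. *Journal of Machine Learning Research*, 24(157), 2023.

[8] D. Zhou. Sharp first-order lower bounds for higher-order smooth nonconvex optimization. arXiv:2606.05438, 2026.

[9] H. Zhang, W. Wu, C. Zhang, Y. Li, C. Zheng, C. Fang, H. Li, and Z. Lin. Matching lower bounds for randomized first-order methods in Hessian-Lipschitz nonconvex optimization. arXiv:2610.00245, 2026.

[10] H. Zhou, M. Sugiyama, and T. Suzuki. Finding stationary points under higher-order smoothness: trapping algorithms and first-order lower bounds. arXiv:2610.02791, 2026.

[11] A. Vasin, A. Tyurin, and A. Gasnikov. Adaptive first-order methods with composite gradient error. arXiv:2610.24863, 2026.

[12] A. Tyurin, Q. Pham, V. Khrulkov, and I. Oseledets. LongTails: automated research in optimization. arXiv:2611.13872, 2026.

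[13] A. Vasin and A. Gasnikov. Applying potential theory to lower bounds for gradient methods with a relative error oracle. arXiv:2611.38643, 2026.

[14] L. Lessard, B. Recht, and A. Packard. Analysis and design of optimization algorithms via integral quadratic constraints. *SIAM Journal on Optimization*, 26(1), 2016.

[15] W. Wu, J. Chen, M. R. Jovanović, and T. T. Georgiou. Tannenbaum's gain-margin optimization meets Polyak's heavy-ball algorithm. arXiv:2409.19882.

[16] C. Lubich. Discretized fractional calculus. *SIAM Journal on Mathematical Analysis*, 17(3), 1986.

[17] M.-D. Choi, T.-Y. Lam, and B. Reznick. Real zeros of positive semidefinite forms I. *Mathematische Zeitschrift*, 171, 1980.

[18] Y. Carmon, J. C. Duchi, O. Hinder, and A. Sidford. Lower bounds for finding stationary points I. *Mathematical Programming*, 184, 2020.

[19] Y. Arjevani, Y. Carmon, J. C. Duchi, D. J. Foster, N. Srebro, and B. Woodworth. Lower bounds for non-convex stochastic optimization. *Mathematical Programming*, 199, 2023.
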